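\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathcal Q}
\newcommand{\hc}{\hat c}
\DeclareMathOperator{\Scal}{Scal}

\title[Steklov eigenvalues and scalar curvature]{Steklov eigenvalues of manifolds with fixed boundary and scalar curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Colbois, El Soufi and Girouard showed that the Steklov eigenvalues of a compact manifold $M$ of dimension $n+1\geq3$ can be made arbitrarily large without changing the metric of the boundary $\Sigma$. We prove that this forces either the scalar curvature or the boundary mean curvature to become arbitrarily negative. If $\Scal\geq-n(n+1)\kappa^2$ and $H\geq-n\kappa$, then
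$\sigma_k\leq C_n\bigl(\kappa+(k/|\Sigma|)^{1/n}\bigr)+C_\Sigma$
for all $k$. Nothing is assumed about the topology, the volume or the Ricci curvature of $M$, or about a collar of $\Sigma$. The growth in $k$ and in $\kappa$ is optimal, and neither curvature bound can be omitted. For spin manifolds, and for all three-manifolds, we also find the sharp constant: for any boundary metric and any $k\geq2$, the supremum of $\sigma_k$ is asymptotic to $n\kappa$ as $\kappa\to\infty$. The sharp bound is proved with a Dirac operator. The general bound follows from the positive mass theorem of Brendle and Wang, applied to an infinite tree of copies of $M$.
\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth compact connected Riemannian manifold of dimension $n+1$, with non-empty boundary $\Sigma$ and outward unit normal $\nu$. The Steklov problem asks for harmonic functions $f$ with $\partial_\nu f=\sigma f$ along $\Sigma$. We list its eigenvalues with multiplicity as $0=\sigma_1<\sigma_2\leq\sigma_3\leq\cdots$, and refer to \cite{survey} for background.

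By Weyl's law, $\sigma_k$ is asymptotic to a dimensional multiple of $(k/|\Sigma|)^{1/n}$, so the high end of the spectrum is governed by the boundary. An individual eigenvalue is not. Colbois, El Soufi and Girouard \cite{CEG} asked how large $\sigma_2$ can be when the boundary is prescribed up to isometry. For $n\geq2$ they showed that it is unbounded, even within a conformal class. Fixing the volume as well does not help in general \cite{CiGi,GiPo}. This leads to the question studied here:

\smallskip
\emph{What must happen inside a manifold with given boundary for its Steklov eigenvalues to be large?}
\smallskip

We will see that the answer involves only the scalar curvature of $M$ and the mean curvature of $\Sigma$.

\subsubsection*{Known upper bounds}
On an orientable surface the genus must be large, by Kokarev's inequality $\sigma_2|\Sigma|\leq8\pi(1+\mathrm{genus})$ \cite{Ko}. In higher dimensions, the known obstructions require considerable control of the interior. Wang and Xia \cite{WaXi} assume non-negative Ricci curvature and a strictly convex boundary. The bounds of \cite{CEG11,Ha} involve the volume of $M$ and a lower Ricci bound for a conformal metric. The comparisons between $\sigma_k$ and the Laplace eigenvalues $\lambda_k$ of $\Sigma$ in \cite{PrSt,Xi,CGH} use the sectional and principal curvatures and, in general, the width of a collar. The curvature-free bounds of \cite{CoGi} depend on the volume of $M$ and on the distances in $M$ between boundary points.

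\subsubsection*{Scalar curvature and mean curvature}
Let $H=\operatorname{div}_\Sigma\nu$ be the mean curvature, so that $H=n$ for the Euclidean unit ball. For $\kappa\geq0$ we consider the condition
\begin{equation}\label{curv}
\Scal\geq-n(n+1)\kappa^2\ \text{ in }M,\qquad H\geq-n\kappa\ \text{ on }\Sigma .
\end{equation}
Both are equalities for the complement of a horoball in the hyperbolic space of curvature $-\kappa^2$. Condition \eqref{curv} bounds neither the volume nor the topology of $M$, and it does not prevent distant parts of $\Sigma$ from being close in $M$.

The boundary metric $g_0$ will enter through its volume and one length scale. An \emph{$r$-chart} at $p\in\Sigma$ is a chart of $\Sigma$ centred at $p$, with image the Euclidean ball of radius $r$, in which the coefficients of $g_0$ satisfy
\[
g_{ij}(0)=\delta_{ij},\quad \tfrac12 I\leq(g_{ij})\leq2I,\quad |\partial g_{ij}|\leq r^{-1},\quad|\partial^2g_{ij}|\leq r^{-2}.
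\]
We call $\Sigma$ \emph{$r$-regular} if it has an $r$-chart at every point. Every closed Riemannian manifold is $r_0$-regular for some $r_0>0$, and is then $r$-regular for all $r\leq r_0$. Our main result is the following.

\begin{thm}\label{thm:main}
For each $n\geq2$ there is a constant $C_n$ with the following property. If $(M^{n+1},g)$ satisfies \eqref{curv} and its boundary is $r_0$-regular, then for every $k\geq1$,
\[
\sigma_k(M,g)\leq C_n\left(\kappa+\frac1{r_0}+\Bigl(\frac k{|\Sigma|}\Bigr)^{\frac1n}\right).
\]
\end{thm}

In particular $\sigma_k\leq C_n'(\sqrt{\lambda_k}+\kappa+r_0^{-1})$; see Remark \ref{rem:laplace}. Under a spin hypothesis we obtain the optimal coefficient of $\kappa$.

\begin{thm}\label{thm:sharp}
In the setting of Theorem \ref{thm:main}, suppose that some finite cover of $M$ is spin, as is always the case in dimension three. Then
\[
\sigma_k(M,g)\leq n\kappa+C_n\left(\frac1{r_0}+\Bigl(\frac k{|\Sigma|}\Bigr)^{\frac1n}+\Bigl(\frac{\kappa k}{|\Sigma|}\Bigr)^{\frac1{n+1}}\right).
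\]
\end{thm}

The metrics with large $\sigma_2$ constructed in \cite{CEG} agree with $g$ near $\Sigma$, so the hypothesis on $\Scal$ cannot be dropped. Deformations of the same kind show that the hypothesis on $H$ cannot be dropped either, and that the term $n\kappa$ is reached in every conformal class.

\begin{thm}\label{thm:examples}
Let $(M^{n+1},g)$ be a compact connected manifold with boundary, $n\geq2$.

\smallskip\noindent
(i) There is $C=C(M,g)$ such that, for all large $\kappa$, some metric $g_\kappa$ conformal to $g$ and equal to $g$ on $\Sigma$ satisfies \eqref{curv} and $\sigma_2(g_\kappa)\geq n\kappa-C$.

\smallskip\noindent
(ii) There are metrics conformal to $g$ and equal to $g$ on $\Sigma$, with scalar curvature at least $\min(0,\inf\Scal_g)$, for which $\sigma_2$ is arbitrarily large.
\end{thm}

Together, these results give a quantitative answer to the question of \cite{CEG}.

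\begin{cor}\label{cor}
Fix $M^{n+1}$, $n\geq2$, and a metric $g_0$ on $\Sigma$. Let $S_k(\kappa)$ be the supremum of $\sigma_k$ over the metrics on $M$ which induce $g_0$ and satisfy \eqref{curv}. There are $c,C,\kappa_0>0$, depending on $M$ and $g_0$, such that
\[
c\,(\kappa+k^{1/n})\leq S_k(\kappa)\leq C\,(\kappa+k^{1/n})\qquad\text{for all }k\geq2,\ \kappa\geq\kappa_0 .
\]
If a finite cover of $M$ is spin, then $S_k(\kappa)=n\kappa+O(\kappa^{1/(n+1)})$ as $\kappa\to\infty$, for each fixed $k\geq2$.
\end{cor}

Condition \eqref{curv} is familiar from the fill-in problem in scalar curvature geometry, which goes back to Shi and Tam \cite{ST} and Gromov \cite{Gr}. There one seeks to bound the minimum or the integral of $H$ in terms of the boundary metric; see \cite{SWW} and the recent papers \cite{Ba,FHH,WW}. Our theorems show that the same hypotheses control the entire Steklov spectrum. Theorem \ref{thm:sharp} can also be seen as a boundary counterpart of the bounds for the bottom of the spectrum of a universal cover in terms of scalar curvature \cite{Da,WZ}.

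The proof of Theorem \ref{thm:sharp} uses only standard elliptic theory, and it implies Theorem \ref{thm:main} for manifolds with a finite spin cover. For other manifolds, Theorem \ref{thm:main} relies on the positive mass theorem with arbitrary ends, in the form proved in the preprint of Brendle and Wang \cite{BW} and stated below as Theorem \ref{thm:pmt}. We do not know whether the coefficient $n$ remains valid without the spin hypothesis, nor whether the error $\kappa^{1/(n+1)}$ can be improved.

\subsection{Plan of the paper}
Section \ref{sec:var} reduces both upper bounds to the existence of one test function concentrated near each small boundary ball. These functions are constructed for spin manifolds in Section \ref{sec:spin} and in general in Section \ref{sec:general}. Theorem \ref{thm:examples} and Corollary \ref{cor} are proved in Section \ref{sec:examples}.

\section{Variational characterisation and concentrated test functions}\label{sec:var}

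We write $\Delta=\operatorname{div}\nabla$ and omit the Riemannian measures from integrals. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $n$.

The numbers $\sigma_k$ are the eigenvalues of the Dirichlet-to-Neumann operator $\Lambda$ on $L^2(\Sigma)$, whose quadratic form is
\[
\langle\Lambda f,f\rangle=\min\Bigl\{\int_M|du|^2\ :\ u\in H^1(M),\ u|_\Sigma=f\Bigr\}.
\]
Upper bounds are usually derived from test functions with disjoint supports, built from distance functions. Condition \eqref{curv} gives no control of the energy of such functions, so we use a weaker notion. Given $a,b>0$, call an open set $B\subset\Sigma$ \emph{$(a,b)$-admissible} if some non-zero $u\in H^1(M)$ satisfies
\begin{equation}\label{adm}
\int_M|du|^2+a\int_{\Sigma\setminus B}u^2\leq b\int_Bu^2 .
\end{equation}
Such a function does not vanish identically on $B$, since otherwise it would be a constant with zero trace.

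\begin{lemma}\label{lem:count}
If $\Sigma$ contains $m\geq2k(a+b)/a$ disjoint $(a,b)$-admissible sets, then
\[
\sigma_k\leq b+\frac{2k}m\,\frac{(a+b)^2}a .
\]
\end{lemma}

\begin{proof}
Let $\phi_j$ be orthonormal eigenfunctions of $\Lambda$. One of the $m$ sets, say $B$, satisfies $\sum_{j<k}\int_B\phi_j^2\leq k/m$. Take $u$ as in \eqref{adm} with $\int_Bu^2=1$, and let $f=\mathbf 1_Bu$. Then $\langle(\Lambda+a)u,u\rangle\leq a+b$ and $\sum_{j<k}\langle f,\phi_j\rangle^2\leq k/m$. By the Cauchy--Schwarz inequality,
\[
1=\langle f,u\rangle^2\leq(a+b)\langle(\Lambda+a)^{-1}f,f\rangle\leq(a+b)\Bigl(\frac k{ma}+\frac1{\sigma_k+a}\Bigr).
\]
With $y=k(a+b)/(ma)\leq\frac12$, this gives $\sigma_k+a\leq(a+b)/(1-y)\leq(a+b)(1+2y)$.
\end{proof}

The admissible sets will be geodesic balls $B(p,r/4)$ of $(\Sigma,g_0)$. If $\Sigma$ is $r$-regular, its balls of radius $r/2$ have volume at most $Cr^n$. A maximal $r/2$-separated set therefore provides
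\begin{equation}\label{packing}
m\geq c\,|\Sigma|\,r^{-n}
\end{equation}
disjoint balls of radius $r/4$. We also need to know that admissibility descends from covers and products.

\begin{lemma}\label{lem:descend}
Let $\pi:\widetilde M\to M$ be a finite Riemannian covering, or the projection of the Riemannian product of $M$ with a closed manifold. If $\widetilde B\subset\partial\widetilde M$ is $(a,b)$-admissible and $\pi(\widetilde B)\subset B$, then $B$ is $(a,b)$-admissible.
\end{lemma}

\begin{proof}
The larger set $\pi^{-1}(B)$ is admissible with the same function $\tilde u$. Let $u(x)$ be the $L^2$ norm of $\tilde u$ on the fibre $\pi^{-1}(x)$. The boundary integrals in \eqref{adm} are unchanged, and $\int_M|du|^2\leq\int_{\widetilde M}|d\tilde u|^2$ by the Cauchy--Schwarz inequality.
\end{proof}

\section{The sharp upper bound on spin manifolds}\label{sec:spin}

Theorem \ref{thm:sharp} will be deduced from Lemma \ref{lem:count} and the next proposition.

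\begin{prop}\label{prop:spin}
Let $(M,g)$ be spin and satisfy \eqref{curv} with $\kappa>0$. If $\Sigma$ has an $r$-chart at $p$, then $B(p,r/4)$ is $(a,b)$-admissible with
\[
a=\frac{n\kappa}{2n+1},\qquad b=n\kappa+\frac Cr .
\]
\end{prop}

The test function will be a power of the length of a spinor. The boundary condition is of the type used for scalar curvature comparison by Lott \cite{Lo}, Wang, Xie and Yu \cite{WXY} and Brendle \cite{Br}. Refined Kato inequalities play a similar role in \cite{Da,WZ}.

Let $\mathcal S$ be the $\mathbb Z_2$-graded real vector bundle associated with the spin structure and the left action of $\mathrm{Spin}(n+1)$ on the Clifford algebra of $\R^{n+1}$. Its rank is $2^{n+1}$. For $X\in TM$, let $c(X)$ be left Clifford multiplication. For $v\in\R^{n+1}$, let $\hc(v)\psi=(-1)^{\deg\psi}\psi\cdot v$. These operators are odd, $c(X)$ is skew-symmetric, $\hc(v)$ is symmetric and parallel, and
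\[
c(X)^2=-|X|^2,\qquad\hc(v)^2=|v|^2,\qquad c(X)\hc(v)=-\hc(v)c(X).
\]
Let $D=\sum_ic(e_i)\nabla_{e_i}$ be the Dirac operator. For a smooth map $V:M\to\R^{n+1}$, put $D_V=D+\hc(V)$. The Lichnerowicz formula gives
\begin{equation}\label{lich}
D_V^2=\nabla^*\nabla+\tfrac14\Scal+|V|^2+\sum_ic(e_i)\hc(\partial_{e_i}V).
\end{equation}

Given a smooth map $\Phi:\Sigma\to S^n$, the operator $J=c(\nu)\hc(\Phi)$ is an even symmetric involution of $\mathcal S|_\Sigma$. It anticommutes with $c(\nu)c(X)$ for $X$ tangent to $\Sigma$, so $J\psi=\psi$ is a local elliptic boundary condition for $D_V$. It anticommutes with $c(\nu)$, so this condition is self-adjoint. Thus $D_V$, on the domain $\{\psi\in H^1:J\psi=\psi\}$, is self-adjoint with discrete spectrum, and its kernel consists of sections smooth up to the boundary \cite[Section 7]{BB}.

\begin{lemma}\label{lem:bdry}
If $\psi$ is smooth and $J\psi=\psi$ on $\Sigma$, then at each point of $\Sigma$,
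\[
\langle\nabla_\nu\psi+c(\nu)D_V\psi,\psi\rangle\leq\Bigl(\langle V,\Phi\rangle-\frac H2+\frac{\sqrt n}2|d\Phi|\Bigr)|\psi|^2 .
\]
\end{lemma}

\begin{proof}
Let $e_1,\dots,e_n$ be an orthonormal frame of $\Sigma$ and $T_i=c(\nu)c(e_i)$. Then
\[
\nabla_\nu\psi+c(\nu)D_V\psi=\sum_iT_i\nabla_{e_i}\psi+c(\nu)\hc(V)\psi .
\]
If $v\perp\Phi$, then $c(\nu)\hc(v)$ anticommutes with $J$. Hence $\langle c(\nu)\hc(V)\psi,\psi\rangle=\langle V,\Phi\rangle|\psi|^2$. Differentiating $\psi=J\psi$ and using $T_iJ=-JT_i$, we get
\[
2\langle T_i\nabla_{e_i}\psi,\psi\rangle=\langle T_i(\nabla_{e_i}J)\psi,\psi\rangle,\qquad
\nabla_{e_i}J=c(\nabla_{e_i}\nu)\hc(\Phi)+c(\nu)\hc(\partial_{e_i}\Phi).
\]
Since the shape operator is symmetric, $\sum_iT_ic(\nabla_{e_i}\nu)\hc(\Phi)=-HJ$. The remaining sum has operator norm at most $\sum_i|\partial_{e_i}\Phi|\leq\sqrt n|d\Phi|$.
\end{proof}

The next lemma is a case of the index formula used in the papers cited above. We include a proof, by Witten's localisation argument \cite{Wi}, which covers both parities of $n$.

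\begin{lemma}\label{lem:index}
If $\Phi$ has degree $\pm1$, then for every $V$ there is $\psi\neq0$ with $D_V\psi=0$ in $M$ and $J\psi=\psi$ on $\Sigma$.
\end{lemma}

\begin{proof}
The index of $D_V$ from even to odd sections does not depend on $V$, and is unchanged by deformations of $g$ in the interior. It suffices to find one choice for which the kernel has dimension one, since the index is then $\pm1$.

Make $g$ Euclidean in coordinates $x$ near an interior point $o$. By Hopf's extension theorem, $\Phi$ extends to a map $W:M\to\R^{n+1}$ which vanishes only at $o$ and equals $\sum_i x_iv_i$ near $o$, for an orthonormal basis $(v_i)$. Take $V=-tW$ with $t$ large. In this proof, constants may depend on everything except $t$. Choose smooth functions with $\chi_1^2+\chi_2^2=1$, where $\chi_1=1$ near $o$ and $\chi_1$ is supported in the region where $g$ is Euclidean and $W$ is linear. For $\psi$ in the domain,
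\begin{equation}\label{ims}
\|D_V\psi\|^2\geq\|D_V(\chi_1\psi)\|^2+\|D_V(\chi_2\psi)\|^2-C\|\psi\|^2 .
\end{equation}
For $\varphi=\chi_2\psi$, integration of \eqref{lich} by parts gives
\[
\|D_V\varphi\|^2\geq(ct^2-Ct)\|\varphi\|^2-\int_\Sigma\langle\nabla_\nu\varphi+c(\nu)D_V\varphi,\varphi\rangle\geq2t\|\varphi\|^2,
\]
by Lemma \ref{lem:bdry} and $\langle V,\Phi\rangle=-t$.

On the support of $\chi_1$, the operator $D_V^2$ equals $-\Delta+t^2|x|^2-t\sum_ic(e_i)\hc(v_i)$. The $n+1$ symmetric involutions $c(e_i)\hc(v_i)$ commute. Their $2^{n+1}$ joint eigenspaces are permuted transitively by the $c(e_i)$, so each is a line. On $\R^{n+1}$ this harmonic oscillator therefore has a one-dimensional kernel, spanned by a Gaussian $\psi_t$, and its next eigenvalue is $2t$.

Testing with $\chi_1\psi_t$ shows that the first eigenvalue of $D_V^2$ on $M$ is at most $C$. Applying \eqref{ims} to $\psi\perp\chi_1\psi_t$ shows that the second is at least $2t-C$. Non-zero eigenvalues of $D_V^2$ have even multiplicity, because $D_V$ is odd. So the first eigenvalue is zero, and it is simple.
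\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:spin}]
Let $B=B(p,r/4)$ and fix a unit vector $v\in\R^{n+1}$. Using the chart, choose $\Phi$ of degree $\pm1$ with $\Phi=-v$ outside a compact subset of $B$ and $|d\Phi|\leq C/r$. Let $\psi$ be given by Lemma \ref{lem:index} for the constant map $V=\mu v$, and put
\[
u=|\psi|^\theta,\qquad\text{where}\quad\mu=\frac{(n+1)\kappa}2,\quad\theta=\frac{2n}{2n+1}.
\]

We first show that $u$ is subharmonic where $\psi\neq0$. On this set write $\psi=s\omega$ with $s=|\psi|$, and let $\alpha=|ds|/s$. From \eqref{lich} and \eqref{curv},
\begin{equation}\label{bochner}
\frac{\Delta s}s=|\nabla\omega|^2+\frac{\Scal}4+\mu^2\geq|\nabla\omega|^2+\frac{\mu^2}{n+1}.
\end{equation}
At a given point choose an orthonormal basis $e_0,\dots,e_n$ with $\nabla s=\alpha s\,e_0$. The equation $D_V\psi=0$ reads
\[
\alpha\,c(e_0)\omega+\sum_{i=0}^nc(e_i)\nabla_{e_i}\omega+\mu\,\hc(v)\omega=0 .
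\]
Take the inner product with $c(e_0)\omega$. The term $i=0$ drops out because $|\omega|=1$, and we obtain $\alpha\leq\sqrt n\,|\nabla\omega|+\mu$. By the Cauchy--Schwarz inequality and \eqref{bochner},
\[
\alpha^2\leq(2n+1)\Bigl(|\nabla\omega|^2+\frac{\mu^2}{n+1}\Bigr)\leq(2n+1)\frac{\Delta s}s .
\]
Hence $\Delta u=\theta u\bigl(\Delta s/s-\alpha^2/(2n+1)\bigr)\geq0$.

At boundary points where $\psi\neq0$, Lemma \ref{lem:bdry} and \eqref{curv} give
\[
\partial_\nu u\leq hu,\qquad h=\theta\Bigl(\mu\langle v,\Phi\rangle+\frac{n\kappa}2+\frac{\sqrt n}2|d\Phi|\Bigr).
\]
Outside $B$ we have $h=-\theta\kappa/2=-a$. On $B$ we have $h\leq n\kappa+C/r$.

For $\varepsilon>0$, the divergence theorem for the Lipschitz vector field $(u-\varepsilon)_+\nabla u$ yields
\[
\int_M|d(u-\varepsilon)_+|^2\leq\int_\Sigma hu\,(u-\varepsilon)_+ .
\]
Letting $\varepsilon\to0$, we find that $u\in H^1(M)$ and that \eqref{adm} holds.
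\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Charts lift to covers, so by Lemma \ref{lem:descend} the conclusion of Proposition \ref{prop:spin} holds whenever a finite cover of $M$ is spin. Put
\[
\xi=\frac k{|\Sigma|},\qquad d=\frac1{r_0}+\xi^{1/n},\qquad\kappa'=\kappa+d,\qquad\frac1r=A\bigl(d+(\kappa'\xi)^{\frac1{n+1}}\bigr),
\]
where $A\geq1$ is to be chosen. Then $r\leq r_0$, and \eqref{curv} holds with $\kappa'$. The $m$ balls in \eqref{packing} are $(a,b)$-admissible with $a=n\kappa'/(2n+1)$ and $b=n\kappa'+C/r$. Since $\xi\leq d^n$, we have $1/r\leq2A\kappa'$, and so
\[
\frac{a+b}a\leq CA,\qquad\frac km\leq C\xi r^n\leq CA^{-n}.
\]
As $n\geq2$, we can fix $A=A(n)$ so that Lemma \ref{lem:count} applies. It gives
\[
\sigma_k\leq n\kappa'+\frac Cr+C\kappa'\xi r^n\leq n\kappa+\frac Cr,
\]
because $\kappa'\xi\leq r^{-n-1}$ and $d\leq1/r$. Finally, $(\kappa'\xi)^{1/(n+1)}\leq(\kappa\xi)^{1/(n+1)}+d$.
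\end{proof}

\begin{rem}
Proposition \ref{prop:spin} uses only one chart. Any non-empty open set $U\subset\Sigma$ contains arbitrarily many disjoint balls $B(p,r/4)$ when $r$ is small, and we may apply Lemma \ref{lem:count} to these, with $\kappa+1/r$ in place of $\kappa$. Thus on a spin manifold satisfying \eqref{curv}, $\sigma_k$ is bounded in terms of $k$, $\kappa$ and $g_0|_U$ alone. In \cite[Proposition 1.2]{CEG}, a bound is obtained by fixing $g$ on an open subset of $M$ which meets the boundary.
\end{rem}

\section{The upper bound on arbitrary manifolds}\label{sec:general}

For a Riemannian manifold $Y$, possibly with boundary, set
\[
\Q_Y(f)=\int_Y\Bigl(|df|^2+\frac12\Scal f^2\Bigr)+\int_{\partial Y}Hf^2 .
\]
The following proposition replaces Proposition \ref{prop:spin}. It makes no assumption on the interior of $M$.

\begin{prop}\label{prop:general}
For $n\geq3$ there are constants $a_n,K_n>0$ with the following property. If the boundary of $(M^{n+1},g)$ is $r$-regular and $p\in\Sigma$, then some non-zero $u\in H^1(M)$ satisfies
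\[
\Q_M(u)+\frac{a_n}r\int_\Sigma u^2\leq\frac{K_n}r\int_{B(p,r/4)}u^2 .
\]
\end{prop}

We deduce it from the case of \cite[Theorem 1.5]{BW} in which the weight is $1$ and the distinguished end is Euclidean, so that the mass is zero. That theorem builds on the positive mass theorems of Schoen and Yau \cite{SY} and of Lesourd, Unger and Yau \cite{LUY}.

\begin{thm}[Brendle--Wang]\label{thm:pmt}
Let $X$ be a complete connected Riemannian manifold without boundary, of dimension $N\geq4$, with an end $E$ isometric to the complement of a ball in $\R^N$. The other ends are arbitrary. Let $q>0$ be a smooth function on $X$ which is a constant multiple of $|z|^{-N-1}$ near infinity in $E$. Then
\[
\Q_X(f)<\int_Xqf^2
\]
for some smooth function $f$ which is constant near infinity in $E$ and has bounded support in $X\setminus E$.
\end{thm}

The idea is as follows. If the proposition fails, then $\Q_M$ has a large surplus near $p$ and a small deficit over the rest of $\Sigma$. We use the surplus of one copy of $M$ to compensate the deficit of another copy near one point. Each copy needs many others, so the construction branches into an infinite tree. On this tree every deficit is compensated, and the surplus of the root is left over to contradict Theorem \ref{thm:pmt}. Since nothing is known about the metric of $M$, all constructions take place outside the copies.

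\subsection{The connecting piece}
We work in $\R^{n+1}=\{(x,t)\}$ and describe rotationally symmetric sets by their profiles in the half-plane $(\rho,t)$, where $\rho=|x|$. Let $T$ be the set whose profile is a smooth open convex subset of $\{\rho>2,\ |t|<1\}$ containing $\{\rho\geq3,\ |t|<1\}$. Thus $T$ is a slot with a rounded edge, and $\partial T$ is flat for $\rho\geq3$.

Given $0<\eta<1/4$, let $\mathcal D$ be a smooth embedded $n$-disc, at distance at least $\eta$ from $T$, whose profile runs as follows:
\begin{itemize}
\item horizontally from $(6,2)$ to $(5,2)$, and then down to $(4,1+\eta)$;
\item around the edge of the slot, at distance exactly $\eta$ from $T$, to $(4,-1-\eta)$;
\item through a half-turn in $\{4\leq\rho\leq5\}$ down to $(4,-3/2)$;
\item horizontally to the point $(0,-3/2)$ on the axis.
\end{itemize}
This disc cuts $\{\rho\leq6,\ |t|\leq2\}\setminus T$ into two parts. Let $G$ be the closure of the part which touches $\partial T$. It is a connected flat Lipschitz domain. Its boundary consists of $\mathcal D$, the \emph{base} $\{\rho\leq6,\ t=-2\}$, the \emph{free face} $\partial T\cap\{\rho\leq6\}$, and two \emph{sides} $\{\rho=6,\ 1\leq\pm t\leq2\}$. The sides will later be glued smoothly to other pieces, and we leave them out of the boundary term of $\Q_G$.

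\begin{lemma}\label{lem:G}
There are $\eta,c_1,K_1>0$, depending only on $n$, such that
\begin{equation}\label{G}
\Q_G(f)+K_1\int_{\mathcal D}f^2\geq c_1\|f\|^2_{H^1(G)}\qquad\text{for all }f\in H^1(G).
\end{equation}
Moreover, $\mathcal D$ is isometric to $(\{|x|\leq6\},\,w^{4/(n+1)}|dx|^2)$ for a smooth function $w\geq1$. Near $|x|=6$ we have $w=1$, and the isometry is $x\mapsto(x,2)$.
\end{lemma}

\begin{proof}
The mean curvature of the free face is bounded independently of $\eta$ and vanishes outside $\Gamma=\partial T\cap\{\rho\leq3\}$. The normal segments of length $\eta$ from $\Gamma$ lie in $G$ and end on $\mathcal D$. Integrating along them gives
\[
\int_\Gamma|H|f^2\leq C\eta\int_G|df|^2+C\int_{\mathcal D}f^2 .
\]
Fix $\eta$ with $C\eta\leq1/2$. Then for $K_1$ large, the left side of \eqref{G} is at least $\frac12\int_G|df|^2+\int_{\mathcal D}f^2$. This controls the $H^1$ norm, because $G$ is connected.

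In terms of the arclength $s\in[0,s_1]$ of the profile, measured from the axis, the metric of $\mathcal D$ is $ds^2+\rho(s)^2g_{S^{n-1}}$. Define $R(s)$ by $R'/R=1/\rho$ and $R(s_1)=6$. With $|x|=R(s)$, the metric becomes $(\rho/R)^2|dx|^2$. Now
\[
\bigl(\log(\rho/R)\bigr)'=(\rho'-1)/\rho\leq0,
\]
with equality near both endpoints. So $\rho/R$ is constant near the centre, equals $1$ near the boundary, and is everywhere at least $1$.
\end{proof}

A flat disc can be turned into $\mathcal D$ across a thin expanding layer. This is a local and elementary version of the expanding cobordisms of Shi, Wang and Wei \cite{SWW}. Let $B=\{|x|\leq6\}\subset\R^n$, and equip $L_0=B\times[0,\delta]$ with the metric
\[
dt^2+w_t^{4/(n+1)}|dx|^2,\qquad w_t=1+\frac t\delta(w-1).
\]
As before, the side $\partial B\times[0,\delta]$ is left out of $\Q_{L_0}$.

\begin{lemma}\label{lem:L}
There are $\delta,K>0$, depending only on $n$, such that for all $f\in H^1(L_0)$,
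\[
\Q_{L_0}(f)+K\int_{B\times\{0\}}f^2-K_1\int_{B\times\{\delta\}}f^2\geq\frac12\int_{L_0}|df|^2 .
\]
\end{lemma}

\begin{proof}
The scalar curvature of $L_0$ is that of the slice $B\times\{t\}$ minus $\frac{4n}{n+1}w_t^{-1}\partial_t^2w_t$. The last term vanishes, so $|\Scal|\leq C$ independently of $\delta$. The outward mean curvature is non-negative at $t=\delta$, since $w\geq1$. At $t=0$ it is at least $-C/\delta$. Integration in $t$ gives
\[
\int_{B\times\{t\}}f^2\leq C\delta\int_{L_0}|df|^2+C\int_{B\times\{0\}}f^2\qquad(0\leq t\leq\delta).
\]
It now suffices to take first $\delta$ small and then $K$ large.
\end{proof}

\subsection{A tree of copies of $M$}

\begin{proof}[Proof of Proposition \ref{prop:general}]
Let $a$ and $\varepsilon<10^{-3}$ be positive constants, depending only on $n$, to be fixed in Step 2. Rescale $g$ so that $r=1/\varepsilon$. In every $r$-chart, $g_0$ is then $C\varepsilon$-close in $C^2$ to the Euclidean metric on $\{|x|\leq1000\}$. Choose a maximal $100$-separated set $p_0=p,p_1,\dots,p_\ell$ in $\Sigma$, and let $B_i$ be the disc $\{|x|\leq6\}$ in an $r$-chart at $p_i$. Note that $B_0\subset B(p,r/4)$.

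We prove the proposition with $a_n=a/\varepsilon$ and $K_n=K/\varepsilon$. If it fails, the quadratic form on the left below is positive on $H^1(M)\setminus\{0\}$. By compactness of the embeddings of $H^1(M)$ in $L^2(M)$ and $L^2(\Sigma)$, there is then $c_M>0$ such that
\begin{equation}\label{M}
\Q_M(f)+a\int_\Sigma f^2-K\int_{B_0}f^2\geq c_M\|f\|^2_{H^1(M)} .
\end{equation}

\smallskip
\textbf{Step 1: the construction.}
Using a fixed cut-off function in each chart, choose a metric $g_1$ on $\Sigma$ which is Euclidean on each $\{|x|\leq7\}$, equals $g_0$ outside the discs $\{|x|\leq8\}$, and is $C\varepsilon$-close to $g_0$ in $C^2$. Regard $w$ as a function on $B_0$ and extend it by $1$ to $\Sigma$. Define a \emph{layer} $L$ and a \emph{slab} $S$ by
\begin{align*}
L&=\Sigma\times[0,\delta],&&g_L=dt^2+w_t^{4/(n+1)}\Bigl(\bigl(1-\tfrac t\delta\bigr)g_0+\tfrac t\delta g_1\Bigr),\\
S&=\Bigl(\Sigma\setminus\bigcup_{i=0}^\ell\operatorname{int}B_i\Bigr)\times[0,1],&&g_S=dt^2+g_1 .
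\end{align*}
A \emph{block} is the union $M\cup L\cup S$, where the face $t=0$ of $L$ is glued to $\partial M$, and the face $t=0$ of $S$ is glued to the corresponding part of the face $t=\delta$ of $L$. A block has $\ell+1$ sockets. The $i$-th socket consists of the disc $B_i\times\{\delta\}\subset L$ and the side $\partial B_i\times[0,1]\subset S$. Its disc is Euclidean if $i\geq1$, and is isometric to $\mathcal D$ if $i=0$.

Consider the infinite rooted tree in which each vertex has $\ell$ children, numbered $1,\dots,\ell$. To each vertex assign a block and a copy of $G$. Glue $\mathcal D$ and the upper side of this copy of $G$ into socket $0$ of the block. If the vertex is the $i$-th child of its parent, glue the base and the lower side of $G$ into socket $i$ of the parent's block. For the root, glue them instead to the Euclidean domain
\[
\Omega=\{t\leq-1\}\setminus\{\rho<6,\ t>-2\}.
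\]

Call the result $Y$. Near the sides all metrics are Euclidean and fit together, so the slabs, the copies of $G$ and $\Omega$ form a smooth Riemannian manifold with boundary. Hence the metric of $Y$ is smooth except across the disjoint closed hypersurfaces $\Sigma\times\{0\}$ and $\Sigma\times\{\delta\}$ of the layers. On these, the two induced metrics agree. The boundary $\partial Y$ is smooth. It consists of the top faces of the slabs, the free faces, and $\Omega\cap\{t=-1\}$. The metric is a product near $\partial Y$, except along the rounded edges $\Gamma$.

Let $X$ be the double of $Y$ along $\partial Y$. It is connected, and the double of $\Omega$ provides a Euclidean end $E$. It is complete, because the rest of $X$ is made of copies of finitely many compact pieces, glued in a locally finite and repeating pattern.

\smallskip
\textbf{Step 2: positivity.}
Let $f$ be an $H^1_{\rm loc}$ function on $Y$ which vanishes on all but finitely many pieces and is constant near infinity in $\Omega$. Let $\Q^*(f)$ be the sum of $\int_\Omega|df|^2$ and of the forms $\Q_M$, $\Q_L$, $\Q_S$, $\Q_G$ over all vertices, the sides being left out.

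Recall that $\delta$ depends only on $n$. Over $B_0$, the metric $g_L$ is $C\varepsilon$-close in $C^2$ to that of $L_0$. Elsewhere $g_L$ and $g_S$ are locally $C\varepsilon$-close in $C^2$ to a flat product, so their scalar and mean curvatures are $O(\varepsilon)$. Lemma \ref{lem:L} and the trace inequality in the $t$ direction therefore give, on each block,
\begin{multline}\label{LS}
\Q_L(f)+\Q_S(f)+K\int_{B_0\times\{0\}}f^2-K_1\int_{B_0\times\{\delta\}}f^2\\
\geq\frac12\int_{L\cup S}|df|^2-C_1\varepsilon\|f\|^2_{H^1(L\cup S)} .
\end{multline}

The discs $U_i=\{|x|\leq200\}$ about the points $p_i$ cover $\Sigma$ with multiplicity at most $C$. On $U_i\times[0,\delta]$, the Poincar\'e inequality bounds $\int f^2$ by $C\int|df|^2+C\int_{B_i\times\{\delta\}}f^2$. The last integral is bounded by the squared $H^1$ norm of $f$ on the copy of $G$ in socket $i$, up to a constant. Summing over $i$, and integrating in $t$ to reach $S$ and $\Sigma$, we obtain
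\begin{equation}\label{P}
\|f\|^2_{H^1(L\cup S)}+\int_\Sigma f^2\leq C_2\Bigl(\int_{L\cup S}|df|^2+\sum\|f\|^2_{H^1(G)}\Bigr).
\end{equation}
Here the sum is over the $\ell+1$ copies of $G$ which meet the block. The constants $C_1$ and $C_2$ depend only on $n$, and not on $a$ or $\varepsilon$. Fix
\[
a=\frac1{C_2}\min\Bigl(\frac12,\frac{c_1}4\Bigr),\qquad\varepsilon\leq\frac a{2C_1}.
\]

Add \eqref{G}, \eqref{M} and \eqref{LS} over all vertices. The terms containing $K$ and $K_1$ cancel. Each copy of $G$ meets at most two blocks, so \eqref{P} gives
\[
\frac12\sum\int_{L\cup S}|df|^2+\frac{c_1}2\sum\|f\|^2_{H^1(G)}\geq a\sum\Bigl(\|f\|^2_{H^1(L\cup S)}+\int_\Sigma f^2\Bigr),
\]
where the sums now run over the vertices. This absorbs both the terms $a\int_\Sigma f^2$ of \eqref{M} and the errors in \eqref{LS}. With $c_*=\min(c_M,a/2,c_1/2)$, we conclude that
\begin{equation}\label{positive}
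\Q^*(f)\geq c_*\|f\|^2_{H^1(Y\setminus\Omega)}+\int_\Omega|df|^2 .
\end{equation}
For a function on $X$, we write $\Q^*$ for the sum of the forms of the two halves.

\smallskip
\textbf{Step 3: smoothing.}
We mollify in the normal direction, as in Miao's work \cite{Mi}. Near a gluing hypersurface $\Sigma\times\{0\}$, $\Sigma\times\{\delta\}$ or $\partial Y$, Fermi coordinates define the smooth structure of $X$. They put the metric in the form $dt^2+\gamma_t$, $|t|\leq t_0$, with $\gamma_t$ continuous and smooth on each side of $t=0$. Let $\mathrm{II}=\frac12\partial_t\gamma_t$ and $h=\operatorname{tr}\mathrm{II}$. For $t\neq0$,
\[
\Scal=\Scal(\gamma_t)-2\partial_th-h^2-|\mathrm{II}|^2 .
\]
The two outward mean curvatures at $t=0$ add up to $h(0^-)-h(0^+)$. Integrating by parts in $t$, we see that the curvature terms of $\Q^*$ in this region are equal to
\begin{equation}\label{firstorder}
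\int\Bigl(\tfrac12\bigl(\Scal(\gamma_t)+h^2-|\mathrm{II}|^2\bigr)f^2+2hf\,\partial_tf\Bigr)
\end{equation}
plus boundary terms at $t=\pm t_0$. The same identity holds for a smooth metric.

Let $\zeta_\tau$ be a mollifier in $t$ supported in $[-\tau,\tau]$, and let $\chi\in C_c^\infty(-1,1)$ equal $1$ near $0$. Replace $\gamma$ by the smooth family
\[
\gamma+\chi(t/\tau)(\zeta_\tau*\gamma-\gamma).
\]
This changes the metric by $O(\tau)$, only where $|t|\leq\tau$, and not at all where the metric is a product. The coefficients in \eqref{firstorder} remain bounded as $\tau\to0$. The form therefore changes by at most a constant times
\[
\int_{|t|\leq\tau}\bigl(\tau|df|^2+f^2+|f||\partial_tf|\bigr)=O(\sqrt\tau)\,\|f\|^2_{H^1(|t|\leq t_0)},
\]
with integrals taken over the modified portion. The modified portions are disjoint from the copies of $\Omega$, and there are only finitely many of them up to isometry. So one small $\tau$, depending on $M$, serves for all of them. By \eqref{positive}, the resulting smooth complete metric on $X$ satisfies
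\begin{equation}\label{positive2}
\Q_X(f)\geq\frac{c_*}2\|f\|^2_{H^1(X\setminus\Omega')}+\int_{\Omega'}|df|^2,
\end{equation}
where $\Omega'$ is the double of $\Omega$.

\smallskip
\textbf{Step 4: the contradiction.}
Let $N=n+1\geq4$ and write $E=\{|z|\geq R\}$. Since $\int_R^\infty s^{1-N}ds<\infty$, integration along rays gives
\[
\int_E|z|^{-N-1}f^2\leq C_R\Bigl(\int_E|df|^2+\int_{\partial E}f^2\Bigr).
\]
The region $\Omega'\setminus E$ is bounded and attached to $X\setminus\Omega'$. By the Poincar\'e and trace inequalities, the right side of \eqref{positive2} controls $\int_{\Omega'\setminus E}f^2$ and $\int_{\partial E}f^2$. Hence $\Q_X(f)\geq\int_Xqf^2$ for all functions $f$ allowed in Theorem \ref{thm:pmt}, where $q$ is a small multiple of a bounded positive smooth function equal to $|z|^{-N-1}$ on $E$. This contradicts Theorem \ref{thm:pmt}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
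Let
\[
\frac1r=A\Bigl(\kappa+\frac1{r_0}+\Bigl(\frac k{|\Sigma|}\Bigr)^{1/n}\Bigr),
\]
with $A=A(n)$ large. Let $\widetilde M$ be the product of $M$ with a round two-sphere of radius $r$. Its dimension is at least $5$. Its scalar curvature is at least $2r^{-2}-n(n+1)\kappa^2\geq0$, and its boundary has mean curvature at least $-n/(Ar)$. This boundary is $cr$-regular, with $c\leq1$ independent of $A$.

Apply Proposition \ref{prop:general} to $\widetilde M$. If $A$ is large, the mean curvature term is absorbed by half of the term containing $a_{n+2}$. So every ball of radius $cr/4$ in $\partial\widetilde M$ is $(a'/r,K'/r)$-admissible, with $a'=a_{n+2}/(2c)$ and $K'=K_{n+2}/c$. By Lemma \ref{lem:descend}, the same holds for every ball of radius $r/4$ in $\Sigma$. By \eqref{packing}, there are at least $cA^nk$ disjoint such balls. For $A$ large, Lemma \ref{lem:count} applies and gives $\sigma_k\leq(a'+2K')/r$.
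\end{proof}

\begin{rem}\label{rem:laplace}
For $r\leq r_0$, the boundary is covered with bounded multiplicity by at most $C|\Sigma|r^{-n}$ coordinate balls of radius $r/10$. A function with zero mean on each of them has Laplace Rayleigh quotient at least $cr^{-2}$. It follows that $(k/|\Sigma|)^{1/n}\leq C(\sqrt{\lambda_k}+r_0^{-1})$. Theorem \ref{thm:main} therefore implies $\sigma_k\leq C(\sqrt{\lambda_k}+\kappa+r_0^{-1})$.
\end{rem}

\section{Large Steklov eigenvalues under curvature constraints}\label{sec:examples}

As in \cite{CEG}, we enlarge the metric conformally away from the boundary. The conformal factors are now chosen so as to keep track of curvature. In this section, constants may depend on $(M,g)$.

\begin{proof}[Proof of Theorem \ref{thm:examples}]
(i) Let $t$ be the distance to $\Sigma$ and let $\beta=\kappa-C_0$, with $C_0$ to be fixed. For large $\kappa$, the set $\{t\leq2/\beta\}$ lies in a fixed collar with Fermi coordinates $(x,t)$. Given a small $\varepsilon>0$, round off the corner of $\max(1-\beta t,\varepsilon)$ to get a smooth convex function $y(t)$, equal to $1-\beta t$ near $0$ and to $\varepsilon$ for $t\geq1/\beta$. Then $|y'|\leq\beta$, and $y\leq1-\beta t+\varepsilon$ on $[0,1/\beta]$.

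Set $g_\kappa=y^{-2}g$. Convexity gives $\Delta y\geq-C\beta$, so that
\begin{align*}
\Scal_{g_\kappa}&=y^2\Scal_g+2ny\Delta y-n(n+1)|dy|^2\geq-C-C\beta-n(n+1)\beta^2,\\
H_{g_\kappa}&=H_g-n\beta .
\end{align*}
Thus \eqref{curv} holds for a suitable $C_0$, independent of $\kappa$ and $\varepsilon$.

The energy of $u$ for $g_\kappa$ is $\int_My^{1-n}|du|_g^2\,dv_g=E_1+E_2$, where $E_1$ comes from $\{t\leq1/\beta\}$ and $E_2$ from the connected manifold $\{t\geq1/\beta\}$. On the first set $dv_g\geq(1-C/\beta)\,dt\,dv_{g_0}$. Also $\int_0^{1/\beta}y^{n-1}dt\leq(1+\varepsilon)^n/(n\beta)$. The Cauchy--Schwarz inequality in $t$ gives
\[
\|u(\cdot,0)-u(\cdot,1/\beta)\|^2_{L^2(\Sigma)}\leq\frac{(1+\varepsilon)^n}{n(\beta-C)}\,E_1 .
\]
On the second set, the Poincar\'e and trace inequalities give a constant $\bar u$ with
\[
\|u(\cdot,1/\beta)-\bar u\|^2_{L^2(\Sigma)}\leq C_\beta\,\varepsilon^{n-1}E_2 .
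\]
If $\int_\Sigma u=0$, the triangle and Cauchy--Schwarz inequalities now yield
\[
\int_\Sigma u^2\leq\int_\Sigma(u-\bar u)^2\leq\Bigl(\frac{(1+\varepsilon)^n}{n(\beta-C)}+C_\beta\,\varepsilon^{n-1}\Bigr)(E_1+E_2).
\]
Taking $\varepsilon$ small in terms of $\beta$, we obtain $\sigma_2(g_\kappa)\geq n\kappa-C$.

\smallskip
(ii) Let $\Delta\varphi=-1$ in $M$ with $\varphi=0$ on $\Sigma$, so that $\varphi>0$ in the interior. Put $\varphi_j=1+j\varphi$ and $g_j=\varphi_j^{4/(n-1)}g$. Then
\[
\Scal_{g_j}=\varphi_j^{-\frac{n+3}{n-1}}\Bigl(\Scal_g\varphi_j+\frac{4nj}{n-1}\Bigr)\geq\min(0,\inf\Scal_g).
\]
Suppose that $\sigma_2(g_j)$ is bounded along a subsequence. The corresponding eigenfunctions $u_j$, with $\int_\Sigma u_j=0$ and $\int_\Sigma u_j^2=1$, have bounded energy $\int_M\varphi_j^2|du_j|_g^2\,dv_g$. A further subsequence converges weakly in $H^1(M,g)$ and strongly in $L^2(\Sigma)$. Since $\varphi_j\to\infty$ locally uniformly in the interior, the limit is constant. But its trace has mean zero and norm one, which is impossible.
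\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The upper bounds are Theorems \ref{thm:main} and \ref{thm:sharp}. For the lower bounds, fix a metric $g$ inducing $g_0$. It satisfies \eqref{curv} for large $\kappa$, and Weyl's law gives $\sigma_k(g)\geq ck^{1/n}$ for all $k\geq2$. By Theorem \ref{thm:examples}(i), we also have $S_k(\kappa)\geq n\kappa-C$.
\end{proof}

\begin{rem}
The term $1/r_0$ cannot be removed from Theorems \ref{thm:main} and \ref{thm:sharp}, at least for $n\geq3$. The connected sum of two copies of $S^1\times S^{n-1}$ is spin and carries a metric of positive scalar curvature. Its fundamental group is free of rank two, so it has finite covers $\Sigma_j$ of unbounded volume with a uniform spectral gap \cite{Bro}. The cylinders $\Sigma_j\times[0,1]$ satisfy \eqref{curv} with $\kappa=0$. By separation of variables their $\sigma_2$ is bounded away from zero, while $|\Sigma_j|^{-1/n}\to0$.
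\end{rem}

\end{document}
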